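\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,bm}

\newcommand{\E}{\ensuremath{{\cal E}}}
\newcommand{\V}{\ensuremath{{\cal V}}}
\newcommand{\K}{\ensuremath{{\cal K}}}
\newcommand{\h}{\ensuremath{{\mathfrak h}}}
\newcommand{\T}{\ensuremath{{\mathbb T}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\av}[1]{[\![#1]\!]_{\ep}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}

\title{Landau--Lifshitz Dynamics of Ferromagnetic Domain Walls and
Spirals in the Deformed Flat-Band Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We derive the Landau--Lifshitz equation from the Schr\"odinger equation
of the deformed flat-band Hubbard model in an arbitrary dimension. The
electrons have spin $1/2$ and finite-range hopping. The hopping strength
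and the on-site repulsion are arbitrary fixed positive numbers, and the
band parameter $\lambda$ is fixed above a threshold which depends only on
the dimension. We first show that the least energy of a magnetic texture
of length scale $1/\ep$ converges, after rescaling, to a micromagnetic
functional with exchange, anisotropy and Dzyaloshinskii--Moriya terms. The
exchange stiffness is positive and is given by a many-body variational
formula. We then prove that every state with this least energy follows
the Landau--Lifshitz equation on the time scale $1/\ep^{2}$, as long as
the solution is smooth. No large-spin, mean-field or weak-coupling limit
is taken, and no ergodic hypothesis is made.
\smallskip

\noindent
{\bf keywords}:
Landau--Lifshitz equation, ferromagnetic domain wall, spiral state,
flat-band Hubbard model, spin stiffness, hydrodynamic limit
\end{abstract}

\tableofcontents

\section{Introduction}

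The motion of domain walls, spirals and other slowly varying textures in
a ferromagnet is described by the Landau--Lifshitz equation \cite{LL}.
This nonlinear classical equation is usually obtained from quantum theory
by replacing spin operators with classical vectors \cite{HK}. For static
textures in spin models there are exact results which need no such
replacement. Alcaraz, Salinas and Wreszinski \cite{ASW} and Gottstein and
Werner \cite{GW} found domain wall ground states of the XXZ ferromagnet.
Matsui \cite{Matsui} and Koma and Nachtergaele \cite{KN} classified the
infinite-volume ground states of the chain. Spontaneous magnetization of
the isotropic model at low temperature in three and more dimensions has
recently been established \cite{OAI}. Less is known about motion.
Fr\"ohlich, Knowles and Lenzmann derived classical spin dynamics in the
large-spin limit and in a mean-field limit with long-range exchange
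\cite{FKL}. In both limits the microscopic interaction becomes classical.
For a fixed short-range interaction, the derivation of a nonlinear
macroscopic equation is a problem of hydrodynamic type. In the derivation
of the Euler equations for fermions by Nachtergaele and Yau \cite{NY}, for
example, an ergodic hypothesis is required.

In a many-electron system the exchange interaction itself has to be
generated by the Coulomb repulsion. Mielke \cite{Mielke} and Tasaki
\cite{Tasaki1} proved that this happens in flat-band Hubbard models, and
Tasaki obtained bounds on the energy of a single spin wave
\cite{Tasaki2,Tasaki3}. Homma and Itoi deformed the hopping of Tasaki's
model by a complex parameter $q$. They constructed exact ground states
with a domain wall and a spiral, in one dimension \cite{HI} and in higher
dimensions \cite{HI2}. These works treat ground states and excitations
with one overturned spin. A moving texture lies far from both, since a
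positive fraction of all spins is overturned.

In this paper, we prove that textures in the deformed flat-band Hubbard
model move according to the Landau--Lifshitz equation. The texture has
length scale $1/\ep$, and we take $q=1+O(\ep)$ so that the domain wall
width is on the same scale. The other parameters of the model remain
fixed as $\ep\to0$. The initial state is specified only by its
magnetization profile and its energy. We identify the continuum energy
(Theorem 1) and the dynamics (Theorem 2). To our knowledge, the
Landau--Lifshitz equation has not been derived before from a short-range
quantum model with a fixed spin, even for the Heisenberg model.

The main difficulty is that the spin current of electrons is not a
function of the magnetization. Its relevant part has size $\ep$, and
virtual charge excitations contribute at the same order. We therefore
take the limit of the wave function to first order in $\ep$. The
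Schr\"odinger equation forces the virtual excitations, on time average, to
take the values which minimize the energy. A gap at zero total momentum
then determines the current. This argument follows the pattern of
Varadhan's method for non-gradient stochastic systems \cite{Varadhan} and
of two-scale convergence \cite{Allaire}. We also use the Hilbert space of
fluctuations \cite{GVV} and the spectral filter of Hastings and Wen
\cite{HW,BMNS}. The last step is a weak--strong uniqueness argument of the
kind known for measure-valued solutions of the Euler equations \cite{BDS}
and for weak solutions of the Landau--Lifshitz equation \cite{DS}.

This paper is organized as follows. In section \ref{sec:model}, we define
the model and state the theorems. In section \ref{sec:stiff}, we introduce
localized electron operators, determine the spin stiffness and construct
states with the least energy. In section \ref{sec:limit}, we take the
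continuum limit of arbitrary low-energy states. In section \ref{sec:LL},
we identify this limit with the solution of the Landau--Lifshitz equation.
Two operator inequalities are proved in the appendix.

\section{The Model \label{sec:model}}

\subsection{Definition of the Model}

Let $d\geq1$, let $L\geq3$ be an integer, and put $\ep=1/L$. The lattice
$\Lambda$ is the union of
\begin{equation}
 \Lambda_{o}=({\mathbb Z}/L{\mathbb Z})^{d}
 \quad\mbox{and}\quad
 \Lambda'=\{x+e_{j}/2 ~|~ x\in\Lambda_{o},\ j=1,\dots,d\}.
\end{equation}
The sites $x$ and $x+e_{j}/2$ $(j=1,\dots,d)$ form the {\em cell} $x$.
A site $r$ has the macroscopic position $\ep r$ in the torus
$\T=({\mathbb R}/{\mathbb Z})^{d}$. We write $c_{r}$ for the column of
electron annihilation operators $(c_{r,\up},c_{r,\dn})$, and
$S_{r}=\frac12c_{r}^{\dagger}\sigma c_{r}$ for the spin, where $\sigma$ is
the vector of Pauli matrices. Translation by $x$ is denoted by $T_{x}$.
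An operator is {\em neutral} if it conserves the electron number.

For each direction $j$ we fix vectors $\kappa_{j},\theta_{j}\in{\mathbb R}^{3}$
and put $K_{j}=\frac12(\kappa_{j}+i\theta_{j})\cdot\sigma$. For
$u=x+e_{j}/2$ we define
\begin{equation}
 b_{u}^{\ep}=e^{-\ep K_{j}/2}c_{x}+\lambda c_{u}+e^{\ep K_{j}/2}c_{x+e_{j}}.
\end{equation}
The Hamiltonian is
\begin{equation}
 H_{\ep}=t\sum_{u\in\Lambda'}(b_{u}^{\ep})^{\dagger}b_{u}^{\ep}
 +U\sum_{r\in\Lambda}c_{r,\up}^{\dagger}c_{r,\up}c_{r,\dn}^{\dagger}c_{r,\dn}
 +\ep^{2}\sum_{x\in\Lambda_{o}}T_{x}\hat V(\ep x),
 \label{eq:H}
\end{equation}
with $t,U,\lambda>0$. Here $\hat V(y)$ is a finite linear combination of
fixed neutral self-adjoint local operators, with smooth real coefficients
depending on $y\in\T$. This term may be zero, or it may represent a weak
magnetic field or crystal anisotropy. The electron number is always
$L^{d}$.

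We write $H$ for the Hamiltonian with $K=0$ and $\hat V=0$, which is
Tasaki's flat-band model, and $b_{u}$ for the corresponding operators.
If $d=1$, $\hat V=0$, $\kappa_{1}=\kappa e_{3}$ and $\theta_{1}=\theta e_{3}$,
then (\ref{eq:H}) is the periodic version of the model of \cite{HI} with
$q=e^{\ep(\kappa+i\theta)}$.

\subsection{Symmetry and Fully Polarized States}

Let $Q^{\ep}$ be the finite list of the operators
$\sqrt t\,b^{\ep}_{e_{j}/2,s}$ $(s=\up,\dn)$ and
$\sqrt U\,c_{r,\up}c_{r,\dn}$ with $r$ in the cell $0$. Products of two
lists are summed over the entries. Then the first two terms of
(\ref{eq:H}) equal $\sum_{x}T_{x}(Q^{\ep\dagger}Q^{\ep})$, and
\begin{equation}
 Q^{\ep}=Q+\ep D(K)+O(\ep^{2}),\qquad H=\sum_{x}T_{x}(Q^{\dagger}Q).
 \label{eq:Qexp}
\end{equation}
For a family $Z=(Z_{1},\dots,Z_{d})$ of traceless $2\times2$ matrices, the
list $D(Z)$ has hopping entries $\frac12\sqrt t\,Z_{j}(c_{e_{j}}-c_{0})$
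and vanishing interaction entries. A global spin rotation acts on the
entries of $Q$ by a unitary matrix.

The single-electron states annihilated by all $b_{u}$ form the flat band.
For $m\in S^{2}$, let $\Omega_{m}$ be the state in which this band is
filled with electrons of spin direction $m$. It satisfies $Q\Omega_{m}=0$.
We denote the corresponding infinite-volume state by $\omega_{m}$, and put
$V(y,m)=\omega_{m}(\hat V(y))$. This is a polynomial in $m$.

A traceless matrix $\frac12(\kappa+i\theta)\cdot\sigma$ acts on spinors,
and hence generates a vector field on $S^{2}$. For
$Z_{j}=\frac12(\kappa+i\theta)\cdot\sigma$ this field is
\begin{equation}
 v_{Z_{j}}(m)=\kappa-(\kappa\cdot m)m-\theta\times m.
 \label{eq:v}
\end{equation}
At $m=e_{3}$ it equals $2(\Re (Z_{j})_{\dn\up},\Im (Z_{j})_{\dn\up},0)$.

\subsection{Main Results}

For a constant $A>0$ and a map $n:\T\to S^{2}$, we define
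\begin{equation}
 \E(n)=\int_{\T}\Bigl[\frac A2\sum_{j}|\partial_{j}n+v_{K_{j}}(n)|^{2}
 +V(y,n)\Bigr]dy
 =\int_{\T}\Bigl[\frac A2\sum_{j}|\nabla_{j}n|^{2}+W(y,n)\Bigr]dy.
 \label{eq:E}
\end{equation}
Here $\nabla_{j}n=\partial_{j}n-\theta_{j}\times n$ and
\begin{equation}
 W(y,m)=V(y,m)+\frac A2\sum_{j}
 \bigl[|\kappa_{j}|^{2}-(\kappa_{j}\cdot m)^{2}
 -2\kappa_{j}\cdot(\theta_{j}\times m)\bigr].
 \label{eq:W}
\end{equation}
Thus $\kappa_{j}$ produces an easy axis and $\theta_{j}$ produces a
Dzyaloshinskii--Moriya term. With $W'$ the gradient in $m$, the
Landau--Lifshitz equation is
\begin{equation}
 \partial_{\tau}n=2\,n\times h,\qquad
 h=A\sum_{j}\nabla_{j}^{2}n-W'(y,n).
 \label{eq:LL}
\end{equation}

We consider sequences of states, pure or mixed, indexed by $\ep$. Such a
sequence has the {\em profile} $n$ if, for every smooth
$\psi:\T\to{\mathbb R}^{3}$,
\begin{equation}
 \lim_{\ep\to0}\ep^{d}\sum_{r\in\Lambda}\psi(\ep r)\cdot\langle S_{r}\rangle
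 =\frac12\int_{\T}\psi\cdot n\,dy.
\end{equation}
Its rescaled energy is $\E_{\ep}=\ep^{d-2}\langle H_{\ep}\rangle$.

\paragraph{Theorem 1}
{\em There is $\lambda_{0}$, depending only on $d$, with the following
property. Let $\lambda\geq\lambda_{0}$, $t>0$ and $U>0$. Then the constant
$A=A(d,\lambda,t,U)$ defined by (\ref{eq:A}) is positive, and the following
holds for all $K$ and $\hat V$.

{\rm (i)} If a sequence has a profile $n$ with $|n|=1$ almost everywhere
and $\E_{\ep}$ is bounded, then $n\in H^{1}(\T)$ and
$\liminf\E_{\ep}\geq\E(n)$.

{\rm (ii)} Every smooth $n:\T\to S^{2}$ is the profile of a sequence of
pure states with $\E_{\ep}\to\E(n)$.}

\paragraph{Theorem 2}
{\em Under the same assumptions, let $n:[0,\tau_{*}]\times\T\to S^{2}$ be
a smooth solution of (\ref{eq:LL}). Take any sequence of states with
profile $n(0,\cdot)$, and let $\langle\cdot\rangle_{\tau}$ be the state
obtained by evolving with $H_{\ep}$ for the time $\tau/\ep^{2}$. If
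$\E_{\ep}\to\E(n(0,\cdot))$, then for every $\tau\in[0,\tau_{*}]$ and every
local operator $O$,
\begin{equation}
 \lim_{\ep\to0}\ep^{d}\sum_{x\in\Lambda_{o}}
 \bigl|\langle T_{x}O\rangle_{\tau}-\omega_{n(\tau,\ep x)}(O)\bigr|=0.
 \label{eq:main}
\end{equation}
In particular, the profile at time $\tau/\ep^{2}$ is $n(\tau,\cdot)$.
More generally, if $\limsup\E_{\ep}\leq\E(n(0,\cdot))+\delta$, then
\begin{equation}
 \limsup_{\ep\to0}\Bigl(1-2\ep^{d}\sum_{r\in\Lambda}
 n(\tau,\ep r)\cdot\langle S_{r}\rangle_{\tau}\Bigr)\leq C\delta,
 \label{eq:stab}
\end{equation}
where $C$ is independent of $\delta$ and of the states.}

\paragraph{ }
There is no restriction on the topology of $n$, so skyrmions are included.
Consider the one-dimensional model of \cite{HI}. On the line, the first
integrand in (\ref{eq:E}) vanishes for the texture with
$n_{3}=-\tanh\kappa(y-y_{0})$ and azimuthal angle $\theta y$. This is the
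continuum form of the exact domain wall and spiral found there. On the
torus, a spiral with wave number $k$ and any constant $n_{3}$ solves
(\ref{eq:LL}) and precesses with the frequency
$2A[(k-\theta)^{2}+\kappa^{2}]n_{3}$. For $K=0$ and $V=0$, all smooth
initial data have smooth solutions for a positive time, and for all times
if $d=1$ \cite{DW}.

We do not obtain a rate of convergence. After a singularity of
(\ref{eq:LL}), we obtain only a measure-valued solution (Lemmas 6 and 7).
The condition $\lambda\geq\lambda_{0}$ is used only in Lemma 2.

\section{Ground States and Spin Stiffness \label{sec:stiff}}

From now on, $C$ denotes a constant independent of $\ep$.

\subsection{Localized Electron Operators}

Define $M:\ell^{2}(\Lambda_{o})\to\ell^{2}(\Lambda')$ by $M_{ux}=1$ if
$|u-x|=1/2$ and $M_{ux}=0$ otherwise. Put
\begin{equation}
 {\sf B}=\begin{pmatrix}\lambda&M^{\rm t}\\-M&\lambda\end{pmatrix},
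 \qquad
 \Gamma={\sf B}\,({\sf B}^{\rm t}{\sf B})^{-1/2},
 \qquad
 c_{r}=\sum_{r'\in\Lambda}\Gamma_{rr'}f_{r'}.
\end{equation}
The matrix ${\sf B}^{\rm t}{\sf B}$ is block diagonal, with blocks
$\lambda^{2}+M^{\rm t}M$ and $\lambda^{2}+MM^{\rm t}$. The matrix $\Gamma$
is orthogonal and respects the lattice symmetries. Its entries decay
exponentially, because its Fourier transform is analytic. The operators
$f_{r}$ are thus canonical fermions, and
\begin{equation}
 b_{u}=\sum_{u'\in\Lambda'}\bigl((\lambda^{2}+MM^{\rm t})^{1/2}\bigr)_{uu'}f_{u'}.
 \label{eq:b}
\end{equation}
So the $f_{x}$ with $x\in\Lambda_{o}$ span the flat band, and $\Omega_{m}$
is a product state over the cells in the $f$ modes. For
$x,x'\in\Lambda_{o}$ we put
\begin{equation}
 S_{x}^{f}=\tfrac12f_{x}^{\dagger}\sigma f_{x},\qquad
 S_{x}^{-}=f_{x,\dn}^{\dagger}f_{x,\up},\qquad
 s_{xx'}=f_{x,\up}f_{x',\dn}+f_{x',\up}f_{x,\dn}.
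\end{equation}
Then
\begin{equation}
 c_{r,\up}c_{r,\dn}=\frac12\sum_{x,x'\in\Lambda_{o}}\Gamma_{rx}\Gamma_{rx'}s_{xx'}
 +\bigl(\mbox{terms with a factor $f_{u}$, $u\in\Lambda'$}\bigr).
 \label{eq:pair}
\end{equation}

We call the cell $x$ {\em regular} if $f_{x}$ is singly occupied and its
other $f$ modes are empty. For a rectangular box $B$ of cells, let
$\Pi_{B}$ be the projection on the states in which all cells of $B$ are
regular and their spins are totally symmetric. On $B$, this space is
spanned by the $\Omega_{m}$. We write $\Pi_{B}^{\perp}=1-\Pi_{B}$ and
$B_{\ell}=\{-\ell,\dots,\ell\}^{d}$. Deviations from local ferromagnetism
are measured by
\begin{equation}
 Y=\sum_{u\in\Lambda'}f_{u}^{\dagger}f_{u}
 +\sum_{x\in\Lambda_{o}}(f_{x}^{\dagger}f_{x}-1)^{2}
 +\sum_{x\in\Lambda_{o}}\sum_{j}s_{x,x+e_{j}}^{\dagger}s_{x,x+e_{j}}.
\end{equation}
The following two lemmas are proved in the appendix.

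\paragraph{Lemma 1}
{\em For every box $B$, we have
$\sum_{x}T_{x}\Pi_{B}^{\perp}\leq2|B|^{5}\,Y$.}

\paragraph{Lemma 2}
{\em For $\lambda\geq\lambda_{0}(d)$ and $t,U>0$, there is $\gamma>0$,
independent of $L$, such that $H\geq\gamma Y$ on the states with $L^{d}$
electrons.}

\subsection{Quasi-Local Operators}

We say that a sequence {\em decays rapidly} if it decays faster than any
power. An operator on the infinite lattice is {\em quasi-local} if it is a
sum $\sum_{\ell}O_{\ell}$, where $O_{\ell}$ is a polynomial in the $f$ modes
of $B_{\ell}$ and $\|O_{\ell}\|$ decays rapidly. It is {\em local in $f$}
if the sum is finite. Polynomials in the $c_{r}$ are quasi-local. We
transfer quasi-local operators to the torus by keeping the terms with
$\ell\leq L/4$. Algebraic relations then hold up to errors smaller than
any power of $\ep$, which we omit. By (\ref{eq:b}) and (\ref{eq:pair}),
\begin{equation}
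 \|Q\,\Pi_{B_{\ell}}\|\mbox{ decays rapidly in }\ell.
 \label{eq:QPi}
\end{equation}

Let $\h_{m}$ be the infinite-volume Fock space built on $\Omega_{m}$.
Translations act on it as unitaries, also denoted by $T_{x}$. A list of
operators applied to $\Omega_{m}$ gives a vector in a direct sum of copies
of $\h_{m}$. For a neutral quasi-local $F$, we put
$\widetilde F=\sum_{x}T_{x}F$. The sum is formal, but $[Q,\widetilde F]$
is a list of quasi-local operators. Define
\begin{equation}
 \V_{m}=\mbox{closure of }\bigl\{[Q,\widetilde F]\Omega_{m}~|~
 F\mbox{ neutral and quasi-local}\bigr\}.
\end{equation}
It is enough to use self-adjoint $F$ which are local in $f$. Indeed,
$[Q,\widetilde F]\Omega_{m}$ depends only on the component of $F\Omega_{m}$
orthogonal to $\Omega_{m}$. For local $F$, this component is also produced
by a self-adjoint local operator. Since the entries of $Q$ are mixed
linearly by spin rotations,
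\begin{equation}
 \sum_{x}[Q,S_{x}^{f}]\,\Omega_{m}=0.
 \label{eq:Ward}
\end{equation}

\subsection{The Spin Stiffness}

Write $\Omega=\Omega_{e_{3}}$, $\h=\h_{e_{3}}$, $\V=\V_{e_{3}}$ and
$G_{j}=\sum_{x}x_{j}[Q,S_{x}^{-}]$. We define the stiffness by
\begin{equation}
 A=\frac12\inf_{F}\bigl\|G_{1}\Omega+[Q,\widetilde F]\Omega\bigr\|^{2},
 \label{eq:A}
\end{equation}
where $F$ runs over neutral quasi-local operators. This is the energy of
a uniform twist of the spins after arbitrary local relaxation.

Let $w_{j}$ be the component of $G_{j}\Omega$ orthogonal to $\V$, and let
$w(Z,m)$ be the component of $D(Z)\Omega_{m}$ orthogonal to $\V_{m}$.

\paragraph{Lemma 3}
{\em We have $w(Z,e_{3})=\sum_{j}(Z_{j})_{\dn\up}w_{j}$ and
$\langle w_{i},w_{j}\rangle=2A\delta_{ij}$. Hence, for all $m$,
\begin{equation}
 \Re\langle w(Z,m),w(Z',m)\rangle
 =\frac A2\sum_{j}v_{Z_{j}}(m)\cdot v_{Z'_{j}}(m).
 \label{eq:Gram}
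\end{equation}
Moreover,
\begin{equation}
 Q^{\dagger}w_{j}=\sum_{x}g_{j}(x)S_{x}^{-}\Omega+\sum_{x}T_{x}\eta_{j,x},
 \label{eq:Qw}
\end{equation}
where $|g_{j}(x)|$ and $\|\eta_{j,x}\|$ decay rapidly,
$\Pi_{\{0\}}\eta_{j,x}=0$, and}
\begin{equation}
 \sum_{x}\eta_{j,x}=0,\qquad\sum_{x}g_{j}(x)=0,\qquad
 \sum_{x}x_{i}\,g_{j}(x)=2A\delta_{ij}.
 \label{eq:moments}
\end{equation}

\paragraph{Proof}
Put $r\cdot Z=\sum_{j}r_{j}Z_{j}$. Since the $Z_{j}$ are traceless, direct
calculation and $Q\Omega=0$ give
$D(Z)\Omega=[Q,\sum_{r}c_{r}^{\dagger}(r\cdot Z)c_{r}]\Omega$. The matrix
$\Gamma^{\rm t}r_{j}\Gamma-r_{j}$ is translation invariant and decays
exponentially. Replacing $c_{r}$ by $f_{r}$ in the sum therefore changes
the vector only by an element of $\V$. Also,
\begin{equation}
 \Bigl[Q,\sum_{x\in{\mathbb Z}^{d}}f_{x}^{\dagger}(x\cdot Z)f_{x}\Bigr]\Omega
 =\sum_{j}(Z_{j})_{\dn\up}G_{j}\Omega,
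 \label{eq:twist}
\end{equation}
and the modes $f_{u}$ contribute nothing. This proves the formula for
$w(Z,e_{3})$.

A reflection or a permutation of the axes maps each entry of $Q$ to a
translate of an entry. By (\ref{eq:Ward}), a shift of the origin in
$G_{j}$ does not change $G_{j}\Omega$. The Hermitian form
$a\mapsto{\rm dist}(\sum_{j}a_{j}G_{j}\Omega,\V)^{2}$ is thus invariant
under the symmetry group of the cube, and so equals $2A|a|^{2}$. This
gives $\langle w_{i},w_{j}\rangle=2A\delta_{ij}$. Equation (\ref{eq:Gram})
follows at $m=e_{3}$ from the remark after (\ref{eq:v}), and in general by
rotation.

To prove (\ref{eq:Qw}), we show that the infimum in (\ref{eq:A}) is
attained. Let $\h^{-}\subset\h$ be the sector with the electron number of
$\Omega$ and with $S^{(3)}_{\rm tot}$ lower by one. Each occupation-number
basis vector of $\h^{-}$ either is some $S_{x}^{-}\Omega$ or has an
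irregular cell. From each translation orbit we choose one representative,
namely $S_{0}^{-}\Omega$ or a vector in which the cell $0$ is irregular.
Let $\K$ be the closed span of the representatives, and let $\K'$ be the
orthogonal complement of $S_{0}^{-}\Omega$ in $\K$. Every $\phi\in\h^{-}$
has a unique expansion $\phi=\sum_{x}T_{x}\phi_{x}$ with $\phi_{x}\in\K$.
If $\phi=O\Omega$ with $O$ quasi-local, then $\|\phi_{x}\|$ decays rapidly.
For such vectors we put $[\phi]=\sum_{x}\phi_{x}$, so that
\begin{equation}
 \langle[\phi],[\phi']\rangle=\sum_{x}\langle\phi,T_{x}\phi'\rangle.
 \label{eq:inner}
\end{equation}

In the $f$ modes, $H$ is an even interaction with exponential decay. Let
$\alpha_{s}$ be its infinite-volume dynamics. We use the Lieb--Robinson
bound \cite{NSY} in the following form. If $O$ is even and supported in
$B_{\ell}$, then $\alpha_{s}(O)$ lies within
$C\|O\|\,|B_{\ell}|\,e^{C|s|-(\ell'-\ell)/C}$ of an operator supported in
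$B_{\ell'}$. Consequently, $\alpha_{s}$ preserves even quasi-local
operators, and so does $\int\chi(s)\alpha_{s}\,ds$ for any bounded, rapidly
decaying $\chi$.

Let $O$ be neutral and quasi-local, and let it lower $S^{(3)}_{\rm tot}$
by one. By (\ref{eq:inner}) and the invariance of $\omega_{e_{3}}$, the
formula $e^{is{\sf H}}[O\Omega]=[\alpha_{s}(O)\Omega]$ defines a unitary
group on $\K$. The vectors $[O\Omega]$ form a dense invariant subspace of
the domain of ${\sf H}$, hence a core, and
\begin{equation}
 \langle[O\Omega],{\sf H}[O\Omega]\rangle=\|[Q,\widetilde O]\Omega\|^{2}.
 \label{eq:form}
\end{equation}
By (\ref{eq:Ward}), ${\sf H}S_{0}^{-}\Omega=0$. If $O$ is local in $f$, the
right side of (\ref{eq:form}) is the limit of
$L^{-d}\langle\widetilde O\Omega,H\widetilde O\Omega\rangle$ on the torus.
We apply Lemma 2 and note that $Y$ dominates the projection on the states
with an irregular cell. Thus (\ref{eq:form}) is at least $\gamma$ times
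the squared norm of the $\K'$ component of $[O\Omega]$. This extends to
quasi-local $O$ by continuity. We conclude that ${\sf H}\geq\gamma$ on
$\K'$.

Now take $O_{j}=Q^{\dagger}G_{j}$. By (\ref{eq:Ward}) and (\ref{eq:inner}),
$[O_{j}\Omega]\in\K'$. Choose a smooth function which equals $E^{-2}$ for
$|E|\geq\gamma$, and write it as $\int\chi(s)e^{isE}ds$. Then $\chi$ is
bounded and decays rapidly. The operator
\begin{equation}
 F_{j}=\int\chi(s)\,\alpha_{s}([H,O_{j}])\,ds
\end{equation}
is quasi-local and satisfies ${\sf H}[F_{j}\Omega]=[O_{j}\Omega]$. Put
$w=G_{j}\Omega-[Q,\widetilde F_{j}]\Omega$. Then
\begin{equation}
 [Q^{\dagger}w]=[O_{j}\Omega]-{\sf H}[F_{j}\Omega]=0.
 \label{eq:null}
\end{equation}
For any neutral quasi-local $F$, we have
$\langle[Q,\widetilde F]\Omega,w\rangle
=\sum_{x}\langle T_{x}F\Omega,Q^{\dagger}w\rangle$.
Only the component of $F\Omega$ in $\h^{-}$ contributes, and the sum
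vanishes by (\ref{eq:null}). Hence $w\perp\V$, that is, $w=w_{j}$.

The expansion of $Q^{\dagger}w_{j}$ in translates of $\K$ is
(\ref{eq:Qw}), with $\eta_{j,x}\in\K'$. The first two identities in
(\ref{eq:moments}) restate (\ref{eq:null}). For the third, we use
$g_{j}(x)=\langle QS_{x}^{-}\Omega,w_{j}\rangle$ to obtain
$\sum_{x}x_{i}g_{j}(x)=\langle G_{i}\Omega,w_{j}\rangle=2A\delta_{ij}$.
\hfill$\Box$

\subsection{States with the Least Energy}

We prove Theorem 1 (ii) and the positivity of $A$. Let $n$ be smooth, and
let $\Psi^{0}_{\ep}$ be the product state in which each cell $x$ is regular
with spin direction $n(\ep x)$. Let $F(y)$ be a smooth family of neutral
self-adjoint operators supported in the $f$ modes of a fixed box. Put
\begin{equation}
 \Psi_{\ep}=\exp\Bigl(i\ep\sum_{x}T_{x}F(\ep x)\Bigr)\Psi_{\ep}^{0}.
\end{equation}
The exponential changes each quasi-local operator by $O(\ep)$ in norm. So
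$\Psi_{\ep}$ has the profile $n$, and the last term of (\ref{eq:H})
contributes $\int V(y,n)\,dy+O(\ep)$ to $\E_{\ep}$.

Fix a cell $x$ and put $y=\ep x$ and
$Z_{j}(y)=-\frac i2(n\times\partial_{j}n)\cdot\sigma$. Then
$v_{Z_{j}}(n)=\partial_{j}n$. Up to a phase, $\Psi^{0}_{\ep}$ is obtained
from $\Omega_{n(y)}$ by rotating each mode $f_{z}$, $z\in\Lambda_{o}$, with
a matrix $1+\ep(z-x)\cdot Z(y)+O(\ep^{2}|z-x|^{2})$. We expand the conjugate
of $T_{x}Q^{\ep}$ by both unitaries to first order, and find
\begin{equation}
 \ep^{-1}\|(T_{x}Q^{\ep})\Psi_{\ep}\|
 =\bigl\|\phi(y)+i[Q,\widetilde{F(y)}]\Omega_{n(y)}\bigr\|+O(\ep),
 \label{eq:trial}
\end{equation}
where
\[
 \phi(y)=\Bigl(D(K)+\sum_{z}[Q,f_{z}^{\dagger}(z\cdot Z(y))f_{z}]\Bigr)\Omega_{n(y)}.
\]
By (\ref{eq:twist}) and Lemma 3, the component of $\phi(y)$ orthogonal to
$\V_{n(y)}$ is $w(K+Z(y),n(y))$. The infimum over $F(y)$ of the squared norm
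in (\ref{eq:trial}) is therefore
$\frac A2\sum_{j}|\partial_{j}n+v_{K_{j}}(n)|^{2}$. This squared norm is
continuous in $y$ for a fixed $F$, and convex in $F$. For any $\delta>0$, a
partition of unity then gives a smooth family $F(y)$ for which it is within
$\delta$ of the infimum everywhere. Letting $\delta\to0$ slowly with $\ep$
proves (ii).

Suppose that $A=0$. Take $K=0$, $\hat V=0$ and a nonconstant $n$. For each
$\delta>0$ we have states with $\E_{\ep}\leq\delta+o(1)$. Let $O$ be a
component of $S^{f}_{e_{j}}-S^{f}_{0}$. It satisfies $\Pi_{B}O\Pi_{B}=0$ for
$B=\{0,e_{j}\}$, so Lemmas 1 and 2 give
$\ep^{d}\sum_{x}|\langle T_{x}O\rangle|\leq C\ep\,\E_{\ep}^{1/2}$. Summation
by parts yields $|\int\partial_{j}\psi\cdot n|\leq C\sqrt\delta\,\sup|\psi|$
for all smooth $\psi$ and all $\delta$. This is a contradiction, and hence
$A>0$.

\section{The Continuum Limit \label{sec:limit}}

In this section, $\langle\cdot\rangle_{\tau}$ $(0\leq\tau\leq\tau_{*})$ is
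a family of states for each $\ep$, continuous in $\tau$, with
$\ep^{d-2}\langle H_{\ep}\rangle_{\tau}\leq C$. Only in subsection
\ref{ssec:motion} do we assume that it solves the Schr\"odinger equation.
We pass to subsequences of $\ep$ without changing the notation.

By (\ref{eq:Qexp}), $H_{\ep}\geq\frac12H-C\ep^{2}L^{d}$. With Lemmas 1 and
2, this gives
\begin{equation}
 \ep^{d}\sum_{x}\langle T_{x}\Pi_{B}^{\perp}\rangle_{\tau}\leq C|B|^{5}\ep^{2},
 \qquad
 \ep^{d}\sum_{x}\langle T_{x}(Q^{\ep\dagger}Q^{\ep})\rangle_{\tau}\leq C\ep^{2}.
 \label{eq:apriori}
\end{equation}
A {\em test operator} $\Phi(\tau,y)$ is a finite linear combination of
quasi-local operators with smooth coefficients on $[0,\tau_{*}]\times\T$.
We write
\begin{equation}
 \av{\Phi}=\int_{0}^{\tau_{*}}d\tau\,\ep^{d}\sum_{x}
 \langle T_{x}\Phi(\tau,\ep x)\rangle_{\tau}.
\end{equation}

\subsection{Limit of the Expectation Values}

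\paragraph{Lemma 4}
{\em Along a subsequence, there are probability measures $\nu_{\tau,y}$ on
$S^{2}$ such that, with $d\mu=d\tau\,dy\,\nu_{\tau,y}(dm)$, every test
operator satisfies}
\begin{equation}
 \lim_{\ep\to0}\av{\Phi}=\int\omega_{m}(\Phi(\tau,y))\,d\mu.
\end{equation}

\paragraph{Proof}
A diagonal argument gives the existence of the limits. For
$\varphi(\tau,y)\geq0$, the functional $O\mapsto\lim\av{\varphi O}$ is
positive. By (\ref{eq:apriori}), it vanishes on every $\Pi_{B}^{\perp}$.
After normalization it is thus a state of infinitely many spins $1/2$,
supported in the symmetric subspace of each finite set. The quantum de
Finetti theorem \cite{HM} states that such a state is a mixture of the pure
product states $\omega_{m}$. The mixing measure is determined by its
moments. It is therefore linear in $\varphi$, and its mass is
$\int\varphi$. Disintegration gives $\nu_{\tau,y}$.
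\hfill$\Box$

\paragraph{ }
An overbar will denote the average with respect to $\nu_{\tau,y}$. The
profile of the states is $\bar m$, since the total spin of one cell has
expectation $m/2$ in $\omega_{m}$.

\subsection{Limit of the First-Order Terms}

We identify $\h_{m}$ with $\h$ by a measurable choice of spin rotations,
and consider the Hilbert space $L^{2}(\mu;\h_{m})$.

\paragraph{Lemma 5}
{\em The vectors $\Phi\Omega_{m}$ are dense in $L^{2}(\mu;\h_{m})$. Along a
subsequence, there are $\xi_{B}\in L^{2}(\mu;\h_{m})$ and a list $\xi$ of
such vectors for which
\begin{align}
 \lim\ep^{-1}\av{\Phi^{\dagger}\Pi_{B}^{\perp}}
 &=\int\langle\Phi\Omega_{m},\xi_{B}\rangle\,d\mu,
 \label{eq:xiB}\\
 \lim\ep^{-1}\av{\Phi^{\dagger}Q^{\ep}}
 &=\int\langle\Phi\Omega_{m},\xi\rangle\,d\mu.
 \label{eq:xi}
\end{align}
Almost everywhere, $\|\xi_{B_{\ell}}\|$ grows at most polynomially in $\ell$,
and}
\begin{equation}
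 \Pi_{B}^{\perp}\xi_{B'}=\xi_{B}\ \ (B\subset B'),\qquad
 \xi_{B+x}=T_{x}\xi_{B},\qquad
 \xi=D(K)\Omega_{m}+\lim_{\ell\to\infty}Q\xi_{B_{\ell}}.
 \label{eq:xiprop}
\end{equation}

\paragraph{Proof}
For a monomial $P(m)=m_{a_{1}}\cdots m_{a_{k}}$, put
\begin{equation}
 P_{N}=\prod_{i=1}^{k}2\,(S^{f}_{iNe_{1}})^{(a_{i})}.
 \label{eq:PN}
\end{equation}
Since $\Omega_{m}$ is a product state, $P_{N}$ converges weakly to $P(m)$ on
$\h_{m}$ as $N\to\infty$. Hence the closed span of the $\Phi\Omega_{m}$
contains all vectors $\varphi(\tau,y)P(m)O\Omega_{m}$. These are total.

By the Schwarz inequality, (\ref{eq:apriori}) and Lemma 4,
\[
 \limsup\ep^{-1}\bigl|\av{\Phi^{\dagger}\Pi_{B}^{\perp}}\bigr|
 \leq C|B|^{5/2}\Bigl(\int\|\Phi\Omega_{m}\|^{2}d\mu\Bigr)^{1/2}.
\]
A diagonal argument and the Riesz theorem give (\ref{eq:xiB}), with
$\int\|\xi_{B}\|^{2}d\mu\leq C|B|^{5}$. The series
$\sum_{\ell\geq1}\ell^{-5d-2}\|\xi_{B_{\ell}}\|^{2}$ is then integrable,
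which gives the polynomial growth.

The first identity in (\ref{eq:xiprop}) follows from
$\Pi_{B}^{\perp}\Pi_{B'}^{\perp}=\Pi_{B}^{\perp}$. For the second, we
translate $\Phi^{\dagger}\Pi_{B}^{\perp}$ by $x$. This only shifts the
coefficients by $\ep x$, so by (\ref{eq:apriori}) it changes the average by
$O(\ep^{2})$. Finally, we write
\[
 Q=Q\Pi_{B_{\ell}}^{\perp}
 +\sum_{\ell'\geq\ell}Q\,\Pi_{B_{\ell'}}\Pi_{B_{\ell'+1}}^{\perp}.
\]
By (\ref{eq:QPi}) and (\ref{eq:apriori}), the contribution of the sum to
$\ep^{-1}\av{\Phi^{\dagger}Q}$ tends to zero as $\ell\to\infty$, uniformly in
$\ep$. The same decomposition shows that $Q\xi_{B_{\ell}}$ converges, in
$L^{2}$ and almost everywhere. Adding the term $\ep D(K)$ of
(\ref{eq:Qexp}), we obtain (\ref{eq:xi}) and the last identity.
\hfill$\Box$

\subsection{Gradient and Energy}

Define a tangent vector $p_{j}(\tau,y,m)\perp m$ by requiring that
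\begin{equation}
 v_{X}(m)\cdot p_{j}=4\Re\bigl\langle
 (f_{e_{j}}^{\dagger}Xf_{e_{j}}-f_{0}^{\dagger}Xf_{0})\Omega_{m},\,
 \xi_{\{0,e_{j}\}}\bigr\rangle
 \label{eq:p}
\end{equation}
for every traceless matrix $X$. At $m=e_{3}$ this means
\begin{equation}
 p_{j}=2(\Re\zeta_{j},\Im\zeta_{j},0),\qquad
 \zeta_{j}=\langle(S_{e_{j}}^{-}-S_{0}^{-})\Omega,\xi_{\{0,e_{j}\}}\rangle.
\end{equation}
The fields $p_{j}$ belong to $L^{2}(\mu)$. The next lemma shows that they
play the role of the gradient of $m$.

\paragraph{Lemma 6}
{\em As distributions, $\partial_{j}\bar m=\bar p_{j}$. Almost everywhere,
for all $Z$,
\begin{equation}
 \Re\langle w(Z,m),\xi\rangle
 =\frac A2\sum_{j}v_{Z_{j}}(m)\cdot\bigl(p_{j}+v_{K_{j}}(m)\bigr).
 \label{eq:key}
\end{equation}
For every smooth $\varphi(\tau)\geq0$,}
\begin{equation}
 \int\varphi\Bigl[\frac A2\sum_{j}|p_{j}+v_{K_{j}}(m)|^{2}+V(y,m)\Bigr]d\mu
 \leq\liminf_{\ep\to0}\int\varphi\,\ep^{d-2}\langle H_{\ep}\rangle_{\tau}\,d\tau.
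 \label{eq:lsc}
\end{equation}

\paragraph{Proof}
Let $\psi(\tau,y)$ be a smooth vector field, and put
$\Phi=\psi\cdot(S^{f}_{e_{j}}-S^{f}_{0})$ and $B=\{0,e_{j}\}$. Since
$\Pi_{B}\Phi\Pi_{B}=0$, we have
$\Phi=\Phi\Pi_{B}^{\perp}+\Pi_{B}^{\perp}\Phi\Pi_{B}$. By (\ref{eq:xiB}) and
(\ref{eq:p}),
\[
 \lim\ep^{-1}\av{\Phi}=2\Re\int\langle\Phi\Omega_{m},\xi_{B}\rangle\,d\mu
 =\frac12\int\psi\cdot p_{j}\,d\mu.
\]
By summation by parts and Lemma 4, the same limit equals
$-\frac12\int\partial_{j}\psi\cdot m\,d\mu$. This proves the first claim.

To prove (\ref{eq:key}), we fix a point at which Lemma 5 holds and rotate
$m$ to $e_{3}$. We evaluate
$\lim_{\ell}\langle Q^{\dagger}w_{j},\xi_{B_{\ell}}\rangle$ with
(\ref{eq:Qw}). If $\Pi_{B}\phi=0$, then (\ref{eq:xiprop}) gives
\[
 \langle T_{x}\phi,\xi_{B_{\ell}}\rangle=\langle\phi,\xi_{B}\rangle
 \quad\mbox{as soon as }B+x\subset B_{\ell}.
\]
For all $\ell$, the left side is bounded by $\|\phi\|$ times a polynomial in
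$|x|$. We may therefore take the limit term by term in rapidly decaying
series of such vectors. The second sum in (\ref{eq:Qw}) contributes
$\sum_{x}\langle\eta_{j,x},\xi_{\{0\}}\rangle=0$. Since $\sum_{x}g_{j}(x)=0$,
the first sum equals $\sum_{x}g_{j}(x)(S_{x}^{-}-S_{0}^{-})\Omega$. We
telescope each difference along a shortest path from $0$ to $x$. A step in
the direction $\pm e_{i}$ contributes $\pm\zeta_{i}$. By (\ref{eq:moments}),
\[
 \lim_{\ell\to\infty}\langle w_{j},Q\xi_{B_{\ell}}\rangle
 =\sum_{x}g_{j}(x)^{*}\sum_{i}x_{i}\zeta_{i}=2A\zeta_{j}.
\]
This gives the term with $p_{j}$ in (\ref{eq:key}). The term with
$v_{K_{j}}$ comes from $D(K)\Omega_{m}$ and (\ref{eq:Gram}).

Now we expand
$\av{\varphi\,(\ep^{-1}Q^{\ep}-\Phi)^{\dagger}(\ep^{-1}Q^{\ep}-\Phi)}\geq0$,
take the limit, and let $\Phi\Omega_{m}$ approach $\xi$. We obtain
\[
 \int\varphi\|\xi\|^{2}d\mu
 \leq\liminf\ep^{-2}\av{\varphi\,Q^{\ep\dagger}Q^{\ep}}.
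\]
At each point, choose $Z$ with $v_{Z_{j}}=p_{j}+v_{K_{j}}$. Then
(\ref{eq:Gram}) and (\ref{eq:key}) give
\[
 \|\xi\|^{2}\geq2\Re\langle w(Z,m),\xi\rangle-\|w(Z,m)\|^{2}
 =\frac A2\sum_{j}|p_{j}+v_{K_{j}}|^{2}.
\]
Lemma 4 applied to $\hat V$ completes the proof of (\ref{eq:lsc}).
\hfill$\Box$

\paragraph{Proof of Theorem 1 (i)}
Take a subsequence along which $\E_{\ep}$ tends to its lower limit, and a
family of states independent of $\tau$. Then $\bar m=n$ has length one, so
$\nu_{\tau,y}$ is the point mass at $n(y)$. By Lemma 6,
$\partial_{j}n=p_{j}\in L^{2}$, and (\ref{eq:lsc}) is the claim.
\hfill$\Box$

\subsection{Equation of Motion \label{ssec:motion}}

We now assume that
$\frac{d}{d\tau}\langle O\rangle_{\tau}=\ep^{-2}\langle i[H_{\ep},O]\rangle_{\tau}$.
Put $\pi_{j}=p_{j}-\theta_{j}\times m$, so that
$\bar\pi_{j}=\nabla_{j}\bar m$.

\paragraph{Lemma 7}
{\em Almost everywhere, $\xi\perp\V_{m}$. Along a subsequence, the profile
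converges for every $\tau$ to a version of $\bar m(\tau,\cdot)$. For every
smooth $\psi(\tau,y)$, the function $\int\psi\cdot\bar m\,dy$ is Lipschitz in
$\tau$, and}
\begin{equation}
 \frac{d}{d\tau}\int\psi\cdot\bar m\,dy
 =\int\Bigl[\partial_{\tau}\psi\cdot\bar m
 -2A\sum_{j}\nabla_{j}\psi\cdot\overline{m\times\pi_{j}}
 -2\psi\cdot\overline{m\times W'(y,m)}\Bigr]dy.
 \label{eq:weak}
\end{equation}

\paragraph{Proof}
Let $F$ be neutral, self-adjoint and local in $f$, and let
$\varphi(\tau,y)$ be real and vanish at $\tau=0,\tau_{*}$. Put
${\bf F}=\sum_{x}\varphi(\tau,\ep x)T_{x}F$. Integration by parts in $\tau$
gives
\[
 \ep^{d-1}\int\langle i[H_{\ep},{\bf F}]\rangle_{\tau}\,d\tau
 =-\ep\,\av{(\partial_{\tau}\varphi)F}\longrightarrow0.
\]
On the other hand,
$[T_{x}Q^{\ep},{\bf F}]=\varphi(\tau,\ep x)T_{x}[Q,\widetilde F]+O(\ep)$. In
$[H_{\ep},{\bf F}]$ the error is multiplied by $T_{x}Q^{\ep}$, so it is
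negligible by (\ref{eq:apriori}). The term with $\hat V$ contributes
$O(\ep)$. From (\ref{eq:xi}) we obtain
\begin{equation}
 \Re\int\varphi\,\bigl\langle i[Q,\widetilde F]\Omega_{m},\xi\bigr\rangle\,d\mu=0.
 \label{eq:orth}
\end{equation}

We replace $F$ in (\ref{eq:orth}) by $FP_{N}$, with $P_{N}$ from
(\ref{eq:PN}). This operator is self-adjoint for large $N$. We expand
$\sum_{x}[Q,T_{x}(FP_{N})]\Omega_{m}$ by the Leibniz rule. In each of the
$k+1$ resulting sums, we label the terms by the position of the factor
inside the commutator. The sums then converge absolutely and uniformly in
$N$. In a fixed term, the other factors move to infinity and away from each
other, and so converge weakly to their expectation values. The sum in which
$F$ is inside the commutator tends weakly to
$P(m)[Q,\widetilde F]\Omega_{m}$. The other sums tend weakly to zero by
(\ref{eq:Ward}).

Thus (\ref{eq:orth}) remains true with $\varphi P(m)$ in place of $\varphi$,
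and its integrand has zero real part almost everywhere. We let $F$ run over
a countable dense set. The vectors $i[Q,\widetilde F]\Omega_{m}$ are then
dense in the complex space $\V_{m}$, and we conclude that $\xi\perp\V_{m}$.

Next, let $\psi(y)$ be a smooth vector field, and put
$X=-\frac i2\psi\cdot\sigma$ and
${\bf X}=\sum_{r}c_{r}^{\dagger}X(\ep r)c_{r}$. Then
\[
 \frac{d}{d\tau}\sum_{r}\psi(\ep r)\cdot\langle S_{r}\rangle_{\tau}
 =-\ep^{-2}\langle[H_{\ep},{\bf X}]\rangle_{\tau}.
\]
The repulsion commutes with ${\bf X}$. For $u=x+e_{j}/2$,
\[
 [b_{u}^{\ep},{\bf X}]=X(\ep u)\,b_{u}^{\ep}
 +\frac\ep2Z_{j}(\ep x)(c_{x+e_{j}}-c_{x})+O(\ep^{2}),
\]
where
\[
 Z_{j}=\partial_{j}X+[K_{j},X]
 =\tfrac12(\kappa_{j}\times\psi-i\nabla_{j}\psi)\cdot\sigma.
\]
The term $X(\ep u)b_{u}^{\ep}$ drops out of
$[(b_{u}^{\ep})^{\dagger}b_{u}^{\ep},{\bf X}]$, because $X$ is
anti-Hermitian. Using (\ref{eq:apriori}), we find
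\begin{align}
 \frac{d}{d\tau}\ep^{d}\sum_{r}\psi(\ep r)\cdot\langle S_{r}\rangle_{\tau}
 ={}&-2\ep^{d-1}\Re\sum_{x}
 \bigl\langle T_{x}\bigl(D(Z(\ep x))^{\dagger}Q^{\ep}\bigr)\bigr\rangle_{\tau}
 \nonumber\\
 &-\ep^{d}\sum_{x}\bigl\langle[T_{x}\hat V(\ep x),{\bf X}]\bigr\rangle_{\tau}+O(\ep).
 \label{eq:current}
\end{align}
The right side is bounded uniformly in $\tau$ and $\ep$. The
Arzel\`a--Ascoli theorem gives the convergence of the profile for every
$\tau$, and the Lipschitz property.

We test (\ref{eq:current}) against a smooth function of $\tau$. By Lemma 4,
the term with $\hat V$ gives the density $-\psi\cdot(m\times V')$. By
(\ref{eq:xi}), the first term gives the density
$-2\Re\langle D(Z)\Omega_{m},\xi\rangle$. Since $\xi\perp\V_{m}$, we may
replace $D(Z)\Omega_{m}$ by $w(Z,m)$ and use (\ref{eq:key}). With $\perp$
denoting the projection orthogonal to $m$, this density becomes
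\begin{equation}
 -A\sum_{j}\bigl(\nabla_{j}\psi\times m+(\kappa_{j}\times\psi)_{\perp}\bigr)
 \cdot\bigl(\pi_{j}+(\kappa_{j})_{\perp}\bigr).
 \label{eq:density}
\end{equation}
For a fixed $j$, which we omit, the scalar product equals
\[
 \nabla\psi\cdot(m\times\pi)+\pi\cdot(\kappa\times\psi)
 +m\cdot(\kappa\times\nabla\psi)-(\kappa\cdot m)\,\psi\cdot(m\times\kappa).
\]
We use $\bar\pi=\nabla\bar m$ and
$\nabla(\kappa\times\psi)=\kappa\times\nabla\psi-(\theta\times\kappa)\times\psi$.
The second and third terms together then integrate to
$\int\psi\cdot(\bar m\times(\theta\times\kappa))\,dy$. By (\ref{eq:W}),
\[
 W'-V'=A\sum_{j}[\theta_{j}\times\kappa_{j}-(\kappa_{j}\cdot m)\kappa_{j}].
\]
The left side of (\ref{eq:current}) tends to
$\frac12\frac{d}{d\tau}\int\psi\cdot\bar m\,dy$. This proves (\ref{eq:weak})
for $\psi$ independent of $\tau$. The general case follows by approximating
$\psi$ with sums of products.
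\hfill$\Box$

\section{The Landau--Lifshitz Equation \label{sec:LL}}

\paragraph{Proof of Theorem 2}
The energy is conserved, so section \ref{sec:limit} applies to any
subsequence of the evolved states. The quantity $\E(n(\tau,\cdot))$ is also
conserved. In this section $\int$ denotes integration over $\T$, repeated
indices $j$ are summed, and $\nabla^{2}=\nabla_{j}\nabla_{j}$. Put
\begin{equation}
 a=m-n,\qquad \rho_{j}=\pi_{j}-\nabla_{j}n,\qquad
 R(\tau)=\int\overline{|a|^{2}+\rho_{j}\cdot\rho_{j}}.
\end{equation}
Since $|m|=|n|=1$, and by Lemma 6,
\begin{equation}
 \overline{|a|^{2}}=-2n\cdot\bar a,\qquad \bar\rho_{j}=\nabla_{j}\bar a.
 \label{eq:rel}
\end{equation}

First, we use the energy. We have $\int\bar p_{j}=0$, so (\ref{eq:lsc}) and
(\ref{eq:W}) give, for almost every $\tau$,
\[
 \int\overline{\tfrac A2\pi_{j}\cdot\pi_{j}+W(y,m)}\leq\E(n)+\delta.
\]
We expand around $n$ and integrate by parts with (\ref{eq:rel}). The result
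is
\[
 \frac A2\int\overline{\rho_{j}\cdot\rho_{j}}
 \leq\delta+\int h\cdot\bar a+C\int\overline{|a|^{2}},
\]
where $h$ is the field in (\ref{eq:LL}). Choose a large constant $\beta$,
and put
\begin{equation}
 \psi=h-\beta n,\qquad\Theta(\tau)=\delta+\int\psi\cdot\bar a.
\end{equation}
By (\ref{eq:rel}), $R\leq C\Theta$ for almost every $\tau$. Also
$\Theta(0)=\delta$.

Next, we use the equation of motion. The solution $n$ satisfies
(\ref{eq:weak}) with $m=n$ and $\pi_{j}=\nabla_{j}n$. We subtract the two
equations, and use
\begin{align*}
 m\times\pi_{j}-n\times\nabla_{j}n
 &=a\times\nabla_{j}n+n\times\rho_{j}+a\times\rho_{j},\\
 m\times W'(y,m)-n\times W'(y,n)
 &=a\times W'(y,n)+n\times W''(y,n)a+O(|a|^{2}).
\end{align*}
The quadratic terms contribute $O(R)$. The linear terms depend only on
$\bar a$, by (\ref{eq:rel}). With the symmetric operator
$J=A\nabla^{2}-W''(y,n)$, integration by parts gives
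\begin{equation}
 \frac{d\Theta}{d\tau}
 =\int\bar a\cdot\bigl[\partial_{\tau}\psi+2h\times\psi+2J(\psi\times n)\bigr]+O(R).
 \label{eq:Theta}
\end{equation}
By (\ref{eq:LL}), we have $2h\times\psi=\beta\,\partial_{\tau}n$ and
$2\psi\times n=-\partial_{\tau}n$. Moreover
$\partial_{\tau}h=J\partial_{\tau}n$. The bracket in (\ref{eq:Theta})
therefore vanishes identically.

We conclude that $d\Theta/d\tau\leq C\Theta$, and hence
$\Theta(\tau)\leq\delta e^{C\tau}$. It follows that
\begin{equation}
 \int(1-n\cdot\bar m)\leq\tfrac12R\leq C\delta e^{C\tau}
\end{equation}
for almost every $\tau$. The left side is continuous, so its bound holds for
every $\tau$. The subsequence was arbitrary, and this proves
(\ref{eq:stab}).

Finally, let $\delta=0$ and fix $\tau$. Every limit profile $\bar m$
satisfies $|\bar m|\leq1$ and $\int n\cdot\bar m=1$, so it equals
$n(\tau,\cdot)$. We apply Lemma 4 to the states at this fixed time. The
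resulting measure on $S^{2}$ has a mean of length one, and so is the point
mass at $n(\tau,y)$. Let $P_{x}$ be the projection on the states in which
the cell $x$ is regular with spin direction $n(\tau,\ep x)$. Then Lemma 4
gives $\ep^{d}\sum_{x}\langle1-P_{x}\rangle_{\tau}\to0$. If $O$ is supported
in the $f$ modes of a box $B$, then
\[
 \bigl|\langle T_{x}O\rangle_{\tau}-\omega_{n(\tau,\ep x)}(O)\bigr|
 \leq C\Bigl(\sum_{z\in B+x}\langle1-P_{z}\rangle_{\tau}\Bigr)^{1/2}+C\ep.
\]
Averaging over $x$ proves (\ref{eq:main}) for such $O$. Every local operator
is a norm limit of these, which completes the proof.
\hfill$\Box$

\appendix

\section{Appendix}

\subsection{Estimate of the Local Projections}

Here, we prove Lemma 1. Let $Y_{B}$ be the sum of the terms of $Y$ supported
in the cells of $B$. It commutes with the occupation number of each mode
$f_{r}$, summed over spin. If a cell of $B$ is irregular, then $Y_{B}\geq1$.

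If all cells of $B$ are regular, then $Y_{B}=\sum_{e}(1-\varsigma_{e})$,
where $\varsigma_{e}$ exchanges the spins on a bond $e$ of $B$. In this
sector $\Pi_{B}$ is the average of all permutations of the spins. The box
contains a path which visits each cell once, so every permutation is a
product of at most $|B|^{2}$ exchanges $\varsigma_{e}$. Hence
\[
 \|\Pi_{B}^{\perp}\Psi\|^{2}
 \leq|B|^{4}\max_{e}\|(1-\varsigma_{e})\Psi\|^{2}
 \leq2|B|^{4}\langle\Psi,Y_{B}\Psi\rangle.
\]
Thus $\Pi_{B}^{\perp}\leq2|B|^{4}Y_{B}$ in all sectors. Each term of $Y$
occurs in at most $|B|$ translates of $Y_{B}$, and the lemma follows.

\subsection{Estimate of the Hamiltonian}

Here, we prove Lemma 2. Fix a state $\Psi$ with $L^{d}$ electrons, and put
\[
 {\sf y}^{2}=\langle\Psi,Y\Psi\rangle,\qquad
 {\sf e}^{2}=\langle\Psi,H\Psi\rangle,\qquad
 N(O)^{2}=\sum_{x}\|(T_{x}O)\Psi\|^{2}.
\]
The seminorm $N$ is translation invariant, and $N(O'O)\leq\|O'\|N(O)$. In
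this proof, $C_{d}$ depends only on $d$, whereas $C$ may also depend on
$\lambda$, $t$ and $U$.

The repulsion gives $N(c_{r,\up}c_{r,\dn})\leq C{\sf e}$. Equation
(\ref{eq:b}) gives
$t\lambda^{2}\sum_{u}\langle f_{u}^{\dagger}f_{u}\rangle\leq{\sf e}^{2}$, so
the last group of terms in (\ref{eq:pair}) has seminorm at most $C{\sf e}$.
We have $s_{xx'}\Pi_{B}=0$ for any box which contains $x$ and $x'$. Lemma 1
therefore gives
\begin{equation}
 N(s_{xx'})\leq C_{d}(1+|x-x'|)^{3d}\,{\sf y}.
 \label{eq:s}
\end{equation}

For $x,x'\in\Lambda_{o}$ and $u\in\Lambda'$,
\[
 \Gamma_{xx'}=\bigl((1+\lambda^{-2}M^{\rm t}M)^{-1/2}\bigr)_{xx'},\qquad
 \lambda\Gamma_{ux'}=-\bigl(M(1+\lambda^{-2}M^{\rm t}M)^{-1/2}\bigr)_{ux'}.
\]
We measure a matrix by the largest row sum of its absolute values, with the
weight $(1+\mbox{distance})^{3d}$. This norm is submultiplicative. For
$\lambda$ larger than a constant depending on $d$, the binomial series shows
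that the two matrices above differ from $1$ and $-M$ by at most
$C_{d}\lambda^{-2}$. We insert this and (\ref{eq:s}) in (\ref{eq:pair}), for
$r=0$ and for $r=u=e_{j}/2$. We obtain
\begin{align*}
 N\bigl(c_{0,\up}c_{0,\dn}-\tfrac12s_{00}\bigr)
 &\leq C_{d}\lambda^{-2}{\sf y}+C{\sf e},\\
 N\bigl(\lambda^{2}c_{u,\up}c_{u,\dn}-s_{0e_{j}}
 -\tfrac12s_{00}-\tfrac12s_{e_{j}e_{j}}\bigr)
 &\leq C_{d}\lambda^{-2}{\sf y}+C{\sf e}.
\end{align*}
Hence $N(s_{00})$ and $N(s_{0e_{j}})$ are at most
$C_{d}\lambda^{-2}{\sf y}+C{\sf e}$.

It remains to control the empty modes $f_{x}$. The electron number is
$L^{d}$, so their number equals the number of doubly occupied modes $f_{x}$
plus $\sum_{u}f_{u}^{\dagger}f_{u}$. The expected number of doubly occupied
modes $f_{x}$ is $N(\frac12s_{00})^{2}$. Therefore
\[
 {\sf y}^{2}=2\sum_{u}\langle f_{u}^{\dagger}f_{u}\rangle
 +\tfrac12N(s_{00})^{2}+\sum_{j}N(s_{0e_{j}})^{2},
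\]
and ${\sf y}\leq C_{d}\lambda^{-2}{\sf y}+C{\sf e}$. If $\lambda_{0}$ is so
large that $C_{d}\lambda_{0}^{-2}\leq1/2$, then ${\sf y}\leq2C{\sf e}$ for
all $\lambda\geq\lambda_{0}$. This proves the lemma.

\end{document}
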